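\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,eucal}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\Bun}{\on{Bun}}
\nc{\Gr}{\on{Gr}}
\nc{\Ran}{\on{Ran}}
\nc{\Shv}{\on{Shv}}
\nc{\Sym}{\on{Sym}}
\nc{\Spec}{\on{Spec}}
\nc{\Frob}{\on{Frob}}
\nc{\scan}{\on{scan}}
\nc{\Ch}{\on{C}}
\nc{\Hh}{\on{H}}
\nc{\BA}{\mathbb A}
\nc{\BD}{\mathbb D}
\nc{\BF}{\mathbb F}
\nc{\BQ}{\mathbb Q}
\nc{\CA}{\mathcal A}
\nc{\CB}{\mathcal B}
\nc{\CC}{\mathcal C}
\nc{\CE}{\mathcal E}
\nc{\CF}{\mathcal F}
\nc{\CH}{\mathcal H}
\nc{\CM}{\mathcal M}
\nc{\CN}{\mathcal N}
\nc{\CO}{\mathcal O}
\nc{\CQ}{\mathcal Q}
\nc{\CY}{\mathcal Y}
\nc{\tB}{\widetilde{\mathcal B}}
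\nc{\fg}{\mathfrak g}
\nc{\fm}{\mathfrak m}

\begin{document}

\title[The Atiyah-Bott formula via a linear system]{The Atiyah-Bott formula \\ via a linear system on the curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{The aim of this paper}

\sssec{}
Let $X$ be a smooth, connected and complete curve over an algebraically closed field $k$. Let $G$ be a smooth group-scheme over $X$ with connected fibers, whose generic fiber is semi-simple and simply connected.

Gaitsgory's paper \cite{Ga2}, which reports on joint work with Lurie, proves three theorems about the stack $\Bun_G$. The central one is the \emph{cohomological product formula}
$$\Ch^*_c(\Ran,\CB)\simeq \Ch^*_{\on{red}}(\Bun_G).$$
Here $\Ran$ is the space of finite non-empty subsets of $X$, and $\CB$ is a sheaf on it built from the cohomology of the stacks $BG_x$. From this one deduces the \emph{Atiyah-Bott formula}
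$$\Ch^*(\Bun_G)\simeq \Sym(\Ch^*(X',M)),$$
and then, over a finite field, the \emph{numerical product formula} for the trace of Frobenius on $\Hh^*(\Bun_G)$.

We give a short proof of all three, with the hypotheses and the coefficients of \cite{Ga2}. The precise statements are Theorems \ref{t:product}, \ref{t:AB} and \ref{t:num}.

\sssec{}
The original formula, over $\mathbb C$, is in \cite{AB}. For constant $G$ and rational coefficients it was proved in all characteristics by Heinloth and Schmitt \cite{HS}.

The proofs of the general case in \cite{GL} and \cite{Ga2} have two stages. The first is non-abelian Poincar\'e duality, which expresses the homology of $\Bun_G$ through the affine Grassmannian. The second converts this into the product formula by a form of Verdier duality on $\Ran$. In \cite{Ga2} the second stage involves sheaves on lax prestacks, the removal of units, factorization algebras and a local duality theorem. Ho \cite{Ho} shortened part of the second stage using chiral Koszul duality; his argument retains the first stage and the local calculation.

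The proof below uses neither stage, and it quotes no lemma from these papers.

\ssec{An affine space in place of the Ran space}

\sssec{}
The known proofs have to exchange a limit with integration over the infinite-dimensional space $\Ran$. We avoid this by integrating over a finite-dimensional space instead.

Fix a large integer $r$. We take a general affine hyperplane $W\simeq \BA^{2r}$ in the space of sections of a line bundle on $X$. To $w\in W$ we attach the divisor $S_w=D+\on{div}(w)$, where $D$ is fixed. Let $\tB_S$ be the sheaf on $W$ whose !-fiber at $w$ is $\bigotimes_{x\in |S_w|}\Ch^*(BG_x)$. Our main result, Theorem \ref{t:main}, says that
\begin{equation}\label{e:intro}
\Hh^i_c(W,\tB_S)\to \Hh^i(\Bun_G) \text{ is an isomorphism for } i<r.
\end{equation}
The product formula and the Atiyah-Bott formula each follow from it in about a page.

\sssec{}
Two properties of $W$ are responsible for \eqref{e:intro}. First, the divisors $S_w$ that pass through $n\leq r$ given points form a non-empty affine subspace, so in this range $W$ behaves like $\Ran$. Second, $W$ is affine. Hence Artin's vanishing theorem confines the contribution of configurations of $n>r$ points to degrees of absolute value $>r$.

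\ssec{Summary}

The proof of \eqref{e:intro} has three steps. Write $\CH_S$ for the group of Zariski germs of sections of $G$ along a divisor $S$.

\sssec{}
Let $\Gr$ classify $G$-bundles trivialized near $D$. Remembering such a bundle only near $S$ defines a \emph{scanning map} $\Gr\times W\to \CH_D/\CH_S$. We filter both sides by the number of poles of the trivialization. On the $n$-th graded piece, the map becomes pullback of cohomology along
$$\{(T,w)\in X^{(n)}\times W \mid\ |T|\subset |S_w|\}\to X^{(n)}.$$
The two properties of $W$ then show that scanning is an equivalence in a range of degrees.

\sssec{}
We divide both sides by $\CH_D$. This preserves the range, and yields the map $\Bun_G\times W\to B\CH_S$. No information about the homology of $\CH_D$ is needed.

\sssec{}
We replace $B\CH_S$ by the stack of $G$-bundles on $S$. This is allowed because a germ equal to $1$ on $S$ stays inside a single rational chart of $G$, where it can be contracted by rescaling.

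\ssec{Sources of the ideas}

Scanning, and the filtration by the number of points, come from topology \cite{Se,Mc}. Their use for $\Bun_G$ is due to Gaitsgory and Lurie \cite{Ga1,GL}. So is the idea of passing through germs of bundles: Corollary \ref{c:germs} is a variant of \cite[Proposition 7.3.17]{GL} (see also \cite[Sect.~17]{Ga2} and \cite{Lu2}), and the big cell is used to prove contractibility already in \cite{Ga1}.

Proposition \ref{p:lift} is a version of the theorem of Drinfeld and Simpson \cite{DS}; compare \cite[Theorem 3.3.6]{GL}. We prove it by the method of Heinloth \cite{He}, which rests on an observation of Pappas and Rapoport \cite{PR}. Our use of $W$ is related to Jouanolou's device \cite{Jo} and to Vassiliev's method for discriminants \cite{Va}. Lemma \ref{l:union} adapts an argument of Beilinson and Drinfeld \cite{BD2}. Section \ref{s:num} is the usual computation with L-functions, as in \cite[Sect.~20]{Ga2}.

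What we believe to be new is Theorem \ref{t:main} and the way in which these ideas combine to prove it.

\ssec{Contents}

Section \ref{s:prelim} recalls general facts about sheaves. Section \ref{s:germs} contains the group theory. In Section \ref{s:main} we state the main result and reduce it to the scanning theorem, which is proved in Section \ref{s:scan}. Sections \ref{s:product}, \ref{s:AB} and \ref{s:num} derive the three formulas. The last two of these sections do not use the Ran space.

\ssec{Conventions and notation}

\sssec{}
Unless they are defined over a test ring (Sect.~\ref{sss:test}), schemes are separated and of finite type over $k$. A prestack is a presheaf of groupoids on such schemes.

We write $X_Z=X\times Z$. A \emph{divisor over $Z$} is an effective relative Cartier divisor $S\subset X_Z$, and $|S|$ is its support. Divisors of degree $n$ are classified by the symmetric power $X^{(n)}$. We put $K=k(X)$. The group-scheme $G$ is automatically affine over $X$, because its generic fiber is affine \cite{An}.

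\sssec{}
By $\Shv(Z)$ we mean the ind-completed derived $\infty$-category in any of the constructible settings of \cite{Ga2}: sheaves in the classical topology, \'etale or $\ell$-adic sheaves, or holonomic D-modules. The ring of coefficients $\Lambda$ has finite cohomological dimension. All functors are derived. Degrees are cohomological and refer to the usual t-structure, not the perverse one.

For a prestack $\CY$, the category $\Shv(\CY)$ is the limit of the categories $\Shv(Z)$, over $Z\to\CY$, under !-pullback. We write $\Ch^*_c(\CY,-)$ for the left adjoint of !-pullback from the point, and put $\Ch_*(\CY)=\Ch^*_c(\CY,\omega_\CY)$ and $\Ch^*(\CY)=\Ch_*(\CY)^\vee$.

\section{Homology of prestacks}\label{s:prelim}

This section lists the standard facts that we use, besides the six operations. It also defines the sheaves attached to classifying stacks.

\ssec{Vanishing and homotopy invariance}

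\sssec{}\label{sss:Artin}
Let $Z$ have dimension $\leq d$, and let $\CF\in\Shv(Z)$ live in degrees $\leq 0$. Then $\Ch^*(Z,\CF)$ lives in degrees $\leq 2d$. If $f:Z\to Z'$ is affine, then $f_*\CF$ lives in degrees $\leq d$. The latter is Artin's theorem \cite[XIV]{SGA4}; in the other two settings it follows likewise from the right perverse t-exactness of $f_*$.

\sssec{}\label{sss:contr}
Call a prestack $\CY$ over $Z$ \emph{contractible} if there is a map $\BA^1\times \CY\to\CY$ over $Z$ that is the identity at $1$ and factors through $Z$ at $0$. Suppose that a map of schemes $p:\Gamma\to Z$ is contractible Zariski-locally on $Z$. By homotopy invariance, the maps $\CF\to p_*p^*\CF$ and $p_!p^!\CF\to\CF$ are then isomorphisms for every $\CF$.

\sssec{}\label{sss:rel}
The \emph{relative homology} of a prestack $f:\CY\to Z$ is
$$\CC(\CY/Z):=f_!f^!\Lambda_Z\in\Shv(Z).$$
This functor takes colimits of prestacks to colimits, and inverts $\BA^1$-homotopy equivalences over $Z$. For a prestack $\CY_0$ over $k$, the complex $\Ch_*(\CY_0)$ lives in degrees $\leq 0$, and
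$$\CC(\CY_0\times \CY/Z)\simeq \Ch_*(\CY_0)\otimes\CC(\CY/Z).$$
If $\CY$ is a scheme smooth over $Z$, then $\CC(\CY/Z)$ is constructible, lives in degrees $\leq 0$ and commutes with *-pullback in $Z$. Its stalks are then the homologies of the fibers.

\ssec{The h-topology}

\sssec{}
The h-topology is generated by Zariski covers and proper surjections. Smooth surjections are h-covers. The functor $\Shv$, with !-pullbacks, is an h-sheaf. This is cohomological descent \cite[V$^{\rm bis}$]{SGA4}, put in categorical form by the Barr-Beck-Lurie theorem \cite[Sect.~4.7]{Lu1}.

Hence sheafifying a prestack changes neither its category of sheaves nor its homology. \emph{From now on prestacks are tacitly sheafified}, and images, unions, quotients and push-outs are formed in h-sheaves. In particular, nilpotents play no role in them.

\sssec{}\label{sss:test}
A \emph{test ring} is a valuation ring $R$ over $k$ with algebraically closed field of fractions. Define $\CY(R)$ as the colimit of the values of $\CY$ on the finitely generated subalgebras of $R$. For the moduli problems below, this is the value of the moduli problem on $R$.

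Test rings give a conservative family of points of the h-topos \cite{GK}. That is, the functors $\CY\mapsto\CY(R)$ are unchanged by sheafification, commute with colimits and finite limits, and jointly detect isomorphisms of sheaves of groupoids.

Since $X^n\to X^{(n)}$ is finite and surjective, every divisor over a test ring $R$ is a sum of graphs of points of $X(R)$.

\ssec{Classifying stacks}

\sssec{}\label{sss:BG}
For a divisor $S$ over $Z$, let $G_S$ be the Weil restriction of $G|_S$ to $Z$. It is a smooth affine group-scheme, and $BG_S$ classifies $G$-bundles on $S$. The object $\CC(BG_S/Z)$ is the geometric realization of $\CC(G_S^\bullet/Z)$. So it commutes with *-pullback, and in any range of degrees $\geq -m$ it agrees with a constructible complex, namely a skeleton. Put
$$\tB_S:=\BD_Z\,\CC(BG_S/Z).$$
This object commutes with !-pullback. Cup product makes it a commutative algebra for the !-tensor product.

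\sssec{}\label{sss:support}
An inequality $S\leq S'$ gives a map $\tB_S\to\tB_{S'}$. This map is an isomorphism if $|S|=|S'|$, because $G_{S'}\to G_S$ is then fiberwise surjective, with kernel a successive extension of vector groups. In particular, the !-fiber of $\tB_S$ at $z\in Z(k)$ is $\bigotimes_{x\in|S_z|}\Ch^*(BG_x)$.

\sssec{}
Restriction of bundles is a map $\Bun_G\times Z\to BG_S$. It induces a map of commutative algebras
\begin{equation}\label{e:ev}
\tB_S\to \omega_Z\otimes\Ch^*(\Bun_G),
\end{equation}
compatible with pullback and with enlarging $S$. We denote the fiber of \eqref{e:ev} by $\CE_S$.

\section{Germs of sections}\label{s:germs}

In this section we compare sections of $G$, and of $G$-bundles, defined on a divisor with those defined near it.

\ssec{The statements}

\sssec{}
Let $S$ be a divisor over $Z$. A \emph{germ along $S$} of a section is a section defined on a Zariski neighborhood of $S$ in $X_Z$, taken up to shrinking the neighborhood. Let $\CH_S$ be the group prestack over $Z$ whose $Z'$-points are germs along $S_{Z'}$ of sections of $G$. Let $\CH^1_S$ be the kernel of $\CH_S\to G_S$.

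\begin{prop}\label{p:lift}
Let $P$ be a $G$-bundle on $X_Z$, and let $\tau$ be a section of $P|_S$. After a smooth cover of $Z$, the section $\tau$ extends to a germ along $S$.
\end{prop}

\begin{prop}\label{p:contract}
There is a divisor $D\neq 0$ on $X$ with the following properties. The group-scheme $G$ is semi-simple over $U:=X-D$. For every $Z$ and every divisor $S\geq D_Z$, the prestack $\CH^1_S$ is contractible over $Z$.
\end{prop}

We fix such a $D$ for the rest of the paper. Before proving the propositions we record a consequence.

\begin{cor}\label{c:germs}
If $S\geq D_Z$, then $\CC(B\CH_S/Z)\to\CC(BG_S/Z)$ is an isomorphism.
\end{cor}

\begin{proof}
Proposition \ref{p:lift} for the trivial bundle gives $G_S=\CH_S/\CH_S^1$. So the $m$-th power $G_S^m$ over $Z$ is the quotient of $\CH_S^m$ by a contractible group. In the simplicial prestack presenting this quotient, every term is $\BA^1$-homotopy equivalent to $\CH_S^m$. Hence $\CC(\CH_S^m/Z)\simeq\CC(G_S^m/Z)$. Now take the geometric realization in $m$.
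\end{proof}

\ssec{A rational chart}

\sssec{}\label{sss:Steinberg}
By the theorems of Tsen, Steinberg \cite{St} and Borel-Springer \cite[8.6]{BS}, every torsor under a connected reductive $K$-group is trivial. In particular, $G_K$ is quasi-split.

As $G_K$ is simply connected, the maximal torus of a Borel subgroup is a product of Weil restrictions of $\mathbb G_m$. The unipotent radicals of Borel subgroups are affine spaces. So the big cell of $G_K$ is isomorphic to an open subset of an affine space over $K$. This has two consequences.

First, $G_K$ satisfies weak approximation: $G(K)$ is dense in $\prod_{x\in \Sigma}G(K_x)$ for every finite set $\Sigma\subset X$. Indeed, this holds for open subsets of affine space, and the $K_x$-points of the big cell are dense in $G(K_x)$.

Second, let $\fg$ be the Lie algebra of $G$, viewed as a vector bundle over $X$. There is a birational map $\phi:G\dashrightarrow\fg$ over $X$ which is a local isomorphism at $1\in G(K)$, sends $1$ to $0$, and has the identity as its differential there.

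\ssec{Proof of Proposition \ref{p:contract}}

\sssec{}
Choose a non-empty open $U\subsetneq X$ over which $G$ is semi-simple and $\phi$ is a local isomorphism along the unit section. We take $D=m\sum_{x\notin U}x$, with $m$ large.

Let $Y$ be either $G$ or $\fg$, and call its unit section $e$. Let $Y^D$ be the dilatation of $Y$ in $e$ along $D$. It equals $Y$ over $U$, and is described as follows at $x\notin U$. Let $t$ be a uniformizer of $\CO=\CO_{X,x}$, write $Y_\CO=\Spec C$, and let $I\subset C$ be the ideal of $e$. Then $Y^D_\CO=\Spec C_m$, where $C_m=C[t^{-m}I]$.

Write $S=D_Z+S'$. Since $t$ is a non-zero-divisor on $X_Z$, sections of $Y$ equal to $e$ on $S$ are the same as sections of $Y^D$ equal to $e$ on $S'$. Such a section maps $|S|$ into the closed subset
$$F_Y:=e(X)\cup Y^D|_D\subset Y^D.$$

\begin{lem}\label{l:chart}
For $m\gg0$, the map $\phi$ defines an isomorphism from a neighborhood of $F_G$ to a neighborhood of $F_\fg$, carrying $F_G$ onto $F_\fg$.
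\end{lem}

Granting the lemma, $\phi$ identifies $\CH^1_S$ with the prestack of germs along $S$ of sections of $\fg$ that vanish on $S$. The latter is contracted by scalar multiplication. This proves the proposition.

\begin{proof}[Proof of Lemma \ref{l:chart}]
Over $U$ there is nothing to prove, so fix $x\notin U$. Write $(C,I)$ for the ring and ideal attached to $G$, and $(C',I')$ for those attached to $\fg$. Using $\phi$, regard both rings as subrings of the local ring of $G_K$ at $1$, and let $\fm$ be its maximal ideal.

Put $\widetilde C_m=(1+tC_m)^{-1}C_m$, and define $\widetilde C'_m$ similarly. The local rings of $\widetilde C_m$ at the primes containing $t$ are the local rings of $G^D$ at the points over $x$. So it suffices to prove that $\widetilde C_m=\widetilde C'_m$.

The ideals $I$ and $I'$ have the same image in $\fm/\fm^2$, since $d\phi$ is the identity. Hence every $c\in I$ can be written as
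$$c=c'+\frac{t^{-a}u}{1+t^{-a}v},\qquad c',v\in I',\quad u\in (I')^2,\quad a\geq0.$$
For $m>a$ we get
$$t^{-m}c=t^{-m}c'+\frac{t^{m-a}\,(t^{-2m}u)}{1+t^{m-a}\,(t^{-m}v)}\in\widetilde C'_m.$$
Apply this to finitely many elements of $I$ that generate the $\CO$-algebra $C$. It gives $C_m\subset\widetilde C'_m$ for $m\gg0$. As $t$ lies in the Jacobson radical of $\widetilde C'_m$, we obtain $\widetilde C_m\subset\widetilde C'_m$. The opposite inclusion follows by symmetry.
\end{proof}

\ssec{Proof of Proposition \ref{p:lift}}

\sssec{}
Let $\CY$ be the stack of triples $(S,P,\tau)$ with $\deg S=d$. It is a $G_S$-torsor over $X^{(d)}\times\Bun_G$, so it is algebraic and smooth over $X^{(d)}$. The first-order deformations of $(P,\tau)$, for fixed $S$, are classified by $\Hh^1(X,\on{ad}(P)(-S))$; see \cite[Sect.~1]{He} for this deformation theory.

It suffices to show that each $k$-point $(S,P,\tau)$ lies in the image of a smooth map $Z\to\CY$ over which the conclusion holds.

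\sssec{}
By Sect.~\ref{sss:Steinberg}, the bundle $P$ has a rational section $\gamma$. Since $P$ is smooth, $\tau$ lifts to the formal neighborhood of $S$. By weak approximation we may therefore assume that $\gamma$ is regular on an open set $X^\circ\supset S$, and that $\gamma|_S=\tau$.

Pick $x\in X^\circ-S$ at which $G$ is semi-simple, and a uniformizer $t$ at $x$. On the formal disc at $x$ the group-scheme $G$ is constant, and $\gamma$ trivializes $P$. Since $X-x$ is affine, the boundary map
$$\fg_x(\!(t)\!)\to\Hh^1(X,\on{ad}(P)(-S))$$
is surjective.

The derivatives of the homomorphisms $\mathbb G_a\to G_x$ span $\fg_x$. Indeed, their span is stable under conjugation, so it is an ideal. It contains the root vectors $e_\alpha$, and hence the brackets $[e_\alpha,e_{-\alpha}]$. These brackets span the Cartan subalgebra, because $G_x$ is simply connected.

\sssec{}
We can thus choose homomorphisms $u_1,\dots,u_s:\mathbb G_a\to G_x$ and integers $n_i$ such that the elements $t^{n_i}du_i(1)$ span the above $\Hh^1$. For $b\in\BA^s$, reglue $P$ at $x$ by the loop $\prod_i u_i(b_it^{n_i})$; see \cite{BL}. This gives a family of bundles $P_b$, with $P_0=P$, which are all identified with $P$ away from $x$. The map
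$$(X^\circ-x)^{(d)}\times\BA^s\to\CY,\qquad (S',b)\mapsto(S',P_b,\gamma|_{S'})$$
lies over $X^{(d)}$. At $(S,0)$ it is surjective on first-order deformations along the fiber, so it is smooth near this point. In this family, $\gamma$ is the required extension. \qed

\section{The product formula over an affine space}\label{s:main}

In this section we construct $W$, state the main result, and reduce it to a statement about the scanning map.

\ssec{The linear system}

\sssec{}
Let $g$ be the genus of $X$. Fix an integer $r\geq\max(g,1)$ and a line bundle $L$ of degree $2r+g$. Then $\Hh^0(X,L)$ has dimension $2r+1$, and it surjects onto $\Hh^0(T,L|_T)$ for every $T\in X^{(r)}$.

The linear functionals on $\Hh^0(X,L)$ that factor through one of these surjections form a constructible set of dimension $\leq r+r$. Choose a functional $\lambda$ outside this set. Then
\begin{equation}\label{e:interp}
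(\lambda,\on{res}):\Hh^0(X,L)\to k\oplus\Hh^0(T,L|_T)
\end{equation}
is surjective whenever $\deg T\leq r$. Put
$$W:=\lambda^{-1}(1)\simeq\BA^{2r}.$$
From now on, unless stated otherwise, $S$ is the divisor over $W$ with fibers $S_w=D+\on{div}(w)$.

\begin{lem}\label{l:incidence}
Let $T$ be a divisor of degree $\leq r$ over a reduced scheme $Z$. Let $\Gamma\subset Z\times W$ be the reduced closed subscheme of pairs $(z,w)$ with $|T_z|\subset|S_w|$. Then $\Gamma$ is contractible over $Z$, Zariski-locally on $Z$.
\end{lem}

\begin{proof}
The maps \eqref{e:interp} form a surjection of vector bundles on $Z$. So locally there is a map $\sigma:Z\to W$ such that $\sigma(z)$ vanishes on $T_z$. The homotopy $(z,w)\mapsto(z,\,sw+(1-s)\sigma(z))$, for $s\in\BA^1$, preserves $\Gamma$.
\end{proof}

\ssec{Statement of the main result}

\sssec{}\label{sss:requiv}
Call a map $\CY\to\CY'$ of prestacks over $W$ an \emph{$r$-equivalence} if the cone of
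$$\Ch^*(W,\CC(\CY/W))\to\Ch^*(W,\CC(\CY'/W))$$
lives in degrees $<-r$. The functor $\Ch^*(W,-)$ commutes with colimits. So, by Sect.~\ref{sss:rel}, the class of $r$-equivalences is stable under colimits, and under products with arbitrary prestacks over $k$.

\begin{thm}\label{t:main}
The restriction map $\Bun_G\times W\to BG_S$ is an $r$-equivalence.
\end{thm}

\begin{cor}\label{c:main}
The complex $\Ch^*_c(W,\CE_S)$ lives in degrees $>r$. In particular, the map $\Hh^i_c(W,\tB_S)\to\Hh^i(\Bun_G)$ is an isomorphism for $i<r$.
\end{cor}

\begin{proof}
The duality $\Ch^*_c(W,\BD\CF)\simeq\Ch^*(W,\CF)^\vee$ holds for constructible $\CF$. By the approximation in Sect.~\ref{sss:BG}, it holds for $\CF=\CC(BG_S/W)$ as well. Moreover $\Ch^*(W,\Lambda)=\Lambda=\Ch_*(W)$. Hence $\Ch^*_c(W,\CE_S)$ is the dual of the cone that appears in Theorem \ref{t:main}.
\end{proof}

\ssec{Reduction to scanning}

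\sssec{}
Let $\Gr(Z)$ consist of pairs $(P,\gamma)$, where $P$ is a $G$-bundle on $X_Z$ and $\gamma$ is a germ along $D_Z$ of a section of $P$.

A neighborhood of $D_Z$ is dense in every fiber of $X_Z\to Z$, and hence is schematically dense. So these pairs have no automorphisms. For the same reason $\CH_S$ is a subgroup of $\CH_D\times W$. Put
$$\CQ:=(\CH_D\times W)/\CH_S.$$
This is a sheaf of sets over $W$.

\sssec{}\label{sss:scan}
We define
$$\scan:\Gr\times W\to\CQ$$
as follows. Given $(P,\gamma)$, use Proposition \ref{p:lift} to choose, locally, a germ $\gamma_1$ along $S$ of a section of $P$. Near $D$ we have $\gamma_1=\gamma h$ with $h\in\CH_D$. Set $\scan(P,\gamma)=h\CH_S$; this does not depend on $\gamma_1$.

Thus $(P,\gamma)$ and $(P',\gamma')$ have the same image exactly when the isomorphism $P\simeq P'$ near $D$ that takes $\gamma$ to $\gamma'$ extends to a neighborhood of $S$.

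\begin{thm}\label{t:scan}
The map $\scan$ is an $r$-equivalence.
\end{thm}

\sssec{Proof of Theorem \ref{t:main}}
Let $h\in\CH_D$ act on $\Gr$ by $(P,\gamma)\mapsto(P,\gamma h^{-1})$, and on $\CQ$ by left translation. Then $\scan$ is equivariant. We have $\CH_D\backslash\Gr=\Bun_G$ by Proposition \ref{p:lift}, while $\CH_D\backslash\CQ=B\CH_S$. The induced map
\begin{equation}\label{e:to germs}
\Bun_G\times W\to B\CH_S
\end{equation}
sends $P$ to its torsor of germs of sections along $S$.

The map \eqref{e:to germs} is the geometric realization of the maps $\CH_D^\bullet\times\Gr\times W\to\CH_D^\bullet\times\CQ$. By Theorem \ref{t:scan} and Sect.~\ref{sss:requiv}, it is an $r$-equivalence. Its composition with $B\CH_S\to BG_S$ is the restriction map, so we conclude by Corollary \ref{c:germs}. \qed

\section{Proof of the scanning theorem}\label{s:scan}

We first describe the scanning map on test rings, where it simply erases the poles that lie away from $S$. This determines the graded pieces of the filtration by the number of poles. It then remains to estimate them.

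\ssec{Poles}

Fix a test ring $R$ with field of fractions $F$, and a point of $W(R)$. We write $S\subset X_R$ for the resulting divisor.

\begin{lem}\label{l:poles}
Let $(P,\gamma)\in\Gr(R)$. The points of $X_F$ at which $\gamma$ is not regular come from a finite subset of $U(R)$, and $\gamma$ extends to the complement of the graphs of its elements.
\end{lem}

We call the elements of this subset the \emph{poles} of $(P,\gamma)$.

\begin{proof}
The complement of a neighborhood of $D_R$ is proper over $R$ and lies in the affine scheme $U_R$. So it is finite over $R$. Choose a finite map $u:U\to\BA^1$. On this complement, $u$ satisfies a monic equation with coefficients in $R$. That equation cuts out a divisor contained in $U_R$, which is a sum of graphs. Hence $\gamma$ is defined away from finitely many graphs of points of $U(R)$.

Suppose that $\gamma$ is regular at the generic point of one of these graphs, and let $\pi$ be a local equation of it. Since $P$ is affine over $X_R$, away from the other graphs $\gamma$ is locally given by functions $f/\pi^m$. If $m>0$, then $f$ vanishes at the generic point of the graph. The graph is integral, so $f$ is divisible by $\pi$. By induction on $m$, this graph can be omitted.
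\end{proof}

\sssec{}
Call a point of $U(R)$ \emph{near} if its graph meets $S$, and \emph{far} otherwise. Since $R$ is local, a point is near exactly when the closed point of its graph lies in $S$. Therefore a near graph is contained in every neighborhood of $S$, and it is disjoint from every far graph.

\begin{lem}\label{l:erase}
The map $\scan:\Gr(R)\to\CQ(R)$, over the given point of $W$, is surjective. Each of its fibers contains exactly one element $y_0$ whose poles are all near. For every $y$ in that fiber, the poles of $y_0$ are the near poles of $y$.
\end{lem}

\begin{proof}
The coset $h\CH_S$ is the image of the trivial bundle with the section $h^{-1}$. This proves surjectivity.

Given $y=(P,\gamma)$, let $T_{\rm near}$ and $T_{\rm far}$ be the unions of the graphs of its near and far poles. Their complements cover $X_R$. Use $\gamma$ to glue $P|_{X_R-T_{\rm far}}$ to the trivial bundle on $X_R-T_{\rm near}$. The resulting point $y_0$ has as its poles the near poles of $y$. It has the same image as $y$, because $X_R-T_{\rm far}$ is a neighborhood of $S$.

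Finally, suppose that $(P,\gamma)$ and $(P',\gamma')$ have only near poles and have the same image. The isomorphism taking $\gamma$ to $\gamma'$ is defined away from the graphs of the poles. By Sect.~\ref{sss:scan}, it is also defined on a neighborhood of $S$, and this neighborhood contains those graphs. So it is defined on all of $X_R$.
\end{proof}

\ssec{The filtrations}

\sssec{}
Let $\Gr_n$ be the Beilinson-Drinfeld Grassmannian over $U^{(n)}$. It classifies a divisor $T\in U^{(n)}$, a $G$-bundle on $X$, and a section of that bundle away from $T$. We use the following classical facts \cite[Sects.~4.5 and 5.3]{BD1}, \cite{Zh}.

\begin{itemize}
\item[(i)] Since $G|_U$ is reductive, $\Gr_n$ is an ind-scheme, ind-proper over $U^{(n)}$.
\item[(ii)] Over the locus of multiplicity-free divisors, $\Gr_n$ is \'etale-locally the product of the base with $n$ copies of the affine Grassmannian $\Gr_x$ of a fiber $G_x$.
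\item[(iii)] The ind-scheme $\Gr_x$ is paved by affine spaces, and is connected because $G_x$ is simply connected. So its reduced homology $\Ch_*^{\on{red}}(\Gr_x)$ lives in degrees $\leq-2$.
\end{itemize}

Let $\partial\Gr_n\subset\Gr_n$ be the locus where the section has fewer than $n$ poles. It is closed. Indeed, it contains everything over the discriminant, and in the product of (ii) it is the locus where some coordinate is the base point.

\sssec{}
Let $\Gr^{\leq n}$ be the image of $\Gr_n$ in $\Gr$, and let $\CQ^{\leq n}$ be the image of $\Gr_n\times W$ in $\CQ$. For $n=-1$ both are taken to be empty.

By Lemma \ref{l:poles}, $\Gr^{\leq n}(R)$ consists of the points with at most $n$ poles. By Lemma \ref{l:erase}, $\CQ^{\leq n}(R)$ consists of the points whose representative $y_0$ has at most $n$ poles. So both filtrations are increasing and exhaustive.

\sssec{}
Consider the closed subscheme
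$$\Gamma_n:=\{(T,w)\mid\ |T|\subset|S_w|\}\subset X^{(n)}\times W.$$
It is proper and quasi-finite over $W$. Hence it is \emph{affine, of dimension $\leq 2r$}. Let $O_n\subset\Gr_n\times W$ be the preimage of the complement of $\Gamma_n$.

\begin{prop}\label{p:pushout}
The following squares are push-outs:
$$
\CD
\partial\Gr_n @>>> \Gr_n \\
@VVV @VVV \\
\Gr^{\leq n-1} @>>> \Gr^{\leq n}
\endCD
\qquad\qquad
\CD
(\partial\Gr_n\times W)\cup O_n @>>> \Gr_n\times W \\
@VVV @VVV \\
\CQ^{\leq n-1} @>>> \CQ^{\leq n}.
\endCD
$$
\end{prop}

\begin{proof}
Evaluate on a test ring $R$. We obtain sets, and the horizontal maps are injective. So in each square we must check that the right vertical map sends the subset into the subset, and sends its complement bijectively onto the complement.

An $R$-point of $\Gr_n$ consists of $T=t_1+\dots+t_n$ and a point of $\Gr(R)$ whose poles are among the $t_i$. It lies in the closed subfunctor $\partial\Gr_n$ if and only if its generic point does, that is, if and only if it has fewer than $n$ poles. If it has $n$ poles, then they determine $T$. This settles the first square.

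An $R$-point of $\Gr_n\times W$ lies in the open subfunctor $O_n$ if and only if its closed point does, that is, if and only if some $t_i$ is far. So a point of the upper left corner has fewer than $n$ near poles. The remaining points correspond to the elements of $\Gr(R)$ with exactly $n$ poles, all of them near. Lemma \ref{l:erase} now settles the second square.
\end{proof}

\ssec{The graded pieces}

\sssec{}
Let $\pi$ denote the projections of $\Gr_n$ and $\partial\Gr_n$ to $X^{(n)}$. Put
$$\CA_n:=\on{Cone}\bigl(\pi_!\omega_{\partial\Gr_n}\to\pi_!\omega_{\Gr_n}\bigr)\in\Shv(X^{(n)}).$$

Let $p$ and $q$ be the projections of $X^{(n)}\times W$ to its two factors. The !-pullback of $\Lambda_W$ to $\Gr_n\times W$ is $\omega_{\Gr_n}\boxtimes\Lambda_W$. So the first push-out shows that the $n$-th graded piece of $\CC(\Gr\times W/W)$ is $q_!p^*\CA_n$.

The union in the second square is the push-out of its two members along their intersection. Hence the $n$-th graded piece of $\CC(\CQ/W)$ is
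$$q_!\on{Cone}(\jmath_!\jmath^*p^*\CA_n\to p^*\CA_n)=q_!\bigl((p^*\CA_n)|_{\Gamma_n}\bigr),$$
where $\jmath$ is the inclusion of the complement of $\Gamma_n$.

Now apply $\Ch^*(W,-)$, using that $q$ is proper and that $W$ is an affine space. We find that on the $n$-th graded pieces, $\scan$ induces the pullback map
\begin{equation}\label{e:graded}
\Ch^*(X^{(n)},\CA_n)\to\Ch^*(\Gamma_n,p^*\CA_n).
\end{equation}

\begin{lem}\label{l:estimate}
The object $\CA_n$ lives in degrees $\leq-3n$.
\end{lem}

\begin{proof}
It is extended by zero from $U^{(n)}$, so we may work there. Let $j$ be the inclusion of the complement of the discriminant; it is an affine morphism.

The ind-schemes $\Gr_n$ and $\partial\Gr_n$ agree over the discriminant. By (i) and proper base change, the !-restriction of $\CA_n$ to the discriminant vanishes. Thus $\CA_n=j_*j^*\CA_n$ on $U^{(n)}$.

By (ii), the object $j^*\CA_n$ is \'etale-locally $\omega\otimes\Ch_*^{\on{red}}(\Gr_x)^{\otimes n}$. The dualizing sheaf $\omega$ lives in degree $-2n$, so by (iii) this object lives in degrees $\leq-4n$. By Artin's theorem, $j_*$ raises degrees by at most $n$.
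\end{proof}

\sssec{Proof of Theorem \ref{t:scan}}
It suffices to show that the cone of \eqref{e:graded} lives in degrees $<-r$ for every $n$.

If $n\leq r$, then \eqref{e:graded} is an isomorphism by Lemma \ref{l:incidence} and Sect.~\ref{sss:contr}.

If $n>r$, combine Lemma \ref{l:estimate} with Sect.~\ref{sss:Artin}. The source of \eqref{e:graded} lives in degrees $\leq 2n-3n<-r$. Since $\Gamma_n$ is affine, the target lives in degrees $\leq 2r-3n<-r$. \qed

\section{The cohomological product formula}\label{s:product}

In this section we pass from $W$ to the Ran space. The point is that every class on $\Ran$ comes from $W$ once $r$ is large.

\ssec{The statement}

\sssec{}
Let $\Ran(Z)$ be the set of finite non-empty subsets $I\subset X(Z)$. Let $D_I$ be the sum of the graphs of the elements of $I$. By Sect.~\ref{sss:support}, the objects $\tB_{D_I}$ form a sheaf $\tB$ on $\Ran$. Its reduced part $\CB=\on{Cone}(\omega_{\Ran}\to\tB)$ is the sheaf of \cite[Sect.~14.1]{Ga2}.

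By a theorem of Beilinson and Drinfeld \cite{BD2}, we have $\Ch_*(\Ran)=\Lambda$. So \eqref{e:ev} gives a map
\begin{equation}\label{e:product}
\Ch^*_c(\Ran,\CB)\to\Ch_*(\Ran)\otimes\Ch^*_{\on{red}}(\Bun_G)=\Ch^*_{\on{red}}(\Bun_G).
\end{equation}

The following is \cite[Theorem 14.1.6]{Ga2}.

\begin{thm}\label{t:product}
The map \eqref{e:product} is an isomorphism.
\end{thm}

\ssec{Proof of Theorem \ref{t:product}}

\sssec{}
Consider the presheaf that sends $Z$ to the set of supports of divisors of positive degree over $Z$. The map to it from $\Ran$ is bijective on test rings. So the two have the same sheafification, and we identify them. In particular, $S$ defines a map $W\to\Ran$.

The divisors with a given support form a filtered poset. By Sect.~\ref{sss:support}, the functor $T\mapsto\CE_T$ inverts all arrows of this poset. Hence the objects $\CE_T$ define a sheaf $\CE$ on $\Ran$, whose pullback to $W$ is $\CE_S$. The fiber of \eqref{e:product} is $\Ch^*_c(\Ran,\CE)$, and we must show that it vanishes.

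\sssec{}
Let $\on{un}:\Ran\times\Ran\to\Ran$ be the union map. The inequalities $T\leq T+T'$ give a map
$$\mu:\on{pr}_1^!\CE\to\on{un}^!\CE,$$
which restricts to the identity on the diagonal. We thus have two maps
$$\alpha,\beta:\Ch^*_c(\Ran\times\Ran,\on{pr}_1^!\CE)\to\Ch^*_c(\Ran,\CE).$$
Here $\alpha$ is the trace along $\on{pr}_1$, and $\beta$ is $\mu$ followed by the trace along $\on{un}$.

\begin{lem}\label{l:union}
The maps $\alpha$ and $\beta$ are homotopic.
\end{lem}

\begin{proof}
The trace along the diagonal is a right inverse of both. The map $\alpha$ is an isomorphism, by the K\"unneth formula and the equality $\Ch_*(\Ran)=\Lambda$.
\end{proof}

\sssec{}
Let $\Ran^{\leq r}\subset\Ran$ consist of the subsets with at most $r$ elements. Let $\Gamma\subset\Ran^{\leq r}\times W$ be given by the set-theoretic condition $I\subset|S_w|$, and let $p:\Gamma\to\Ran^{\leq r}$ be the projection. Apply Lemma \ref{l:incidence} over each scheme mapping to $\Ran^{\leq r}$, and pass to the colimit. This shows that
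$$\Ch^*_c(\Gamma,p^!\CE)\to\Ch^*_c(\Ran^{\leq r},\CE)$$
is an isomorphism.

Map $\Gamma$ to $\Ran\times\Ran$ by $(I,w)\mapsto(I,|S_w|)$. This induces a map $\kappa$ from $\Ch^*_c(\Gamma,p^!\CE)$ to the source of $\alpha$ and $\beta$. Under the above isomorphism, $\alpha\circ\kappa$ is the natural map
\begin{equation}\label{e:trunc}
\Ch^*_c(\Ran^{\leq r},\CE)\to\Ch^*_c(\Ran,\CE).
\end{equation}
On the other hand, $I\cup|S_w|=|S_w|$ on $\Gamma$. So $\beta\circ\kappa$ factors through $\Ch^*_c(W,\CE_S)$.

By Lemma \ref{l:union} and Corollary \ref{c:main}, the map \eqref{e:trunc} is zero on cohomology in degrees $\leq r$. This holds for all large $r$, and $\Ran$ is the filtered colimit of the prestacks $\Ran^{\leq r}$. Therefore $\Ch^*_c(\Ran,\CE)=0$. \qed

\section{The Atiyah-Bott formula}\label{s:AB}

In this section $\Lambda$ is a field of characteristic $0$. We compute the source of \eqref{e:intro} directly, again by treating $n\leq r$ and $n>r$ separately.

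\ssec{The statement}

\sssec{}\label{sss:good}
As in \cite{Ga2}, assume that $G$ is semi-simple over a non-empty open subset $\mathbf j:X'\hookrightarrow X$, and that $\Ch_*(G_x)=\Lambda$ for $x\notin X'$. For example, the latter fibers may be unipotent.

Let $G_0$ be the split form of $G|_{X'}$. The algebra $\Hh^*(BG_0)$ is polynomial, on generators of degrees $2e$ with $e\geq2$. Let $M_0$ be its graded space of indecomposables. The finite group $\Theta=\on{Out}(G_0)$ acts on $M_0$, and $G|_{X'}$ determines a $\Theta$-torsor on $X'$. Let $M\in\Shv(X')$ be the twist of $\omega_{X'}\otimes M_0$ by this torsor. Its !-fiber $M_x$ is the space of indecomposables of $\Hh^*(BG_x)$.

The following is \cite[Theorem 19.1.4]{Ga2}.

\begin{thm}\label{t:AB}\hfill

\smallskip
\noindent{\em(a)} There is an isomorphism of commutative algebras $\Sym(\Ch^*(X',M))\simeq\Ch^*(\Bun_G)$.

\smallskip
\noindent{\em(b)} If $k=\overline\BF_q$, and $X$, $X'$ and $G$ are defined over $\BF_q$, then it can be chosen to commute with Frobenius.
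\end{thm}

\ssec{Construction of the map}

Put $\CM=\mathbf j_*M$ and $V=\Ch^*(X,\CM)=\Ch^*(X',M)$. Let $\tB_X\in\Shv(X)$ be the object attached to the diagonal divisor, and let $\CB_X$ be its reduced part.

\begin{lem}\label{l:split}
There is a map $\CM\to\tB_X$ that induces isomorphisms $\Sym(\CM_x)\simeq\Ch^*(BG_x)$ on the !-fibers at all $x\in X$. In case {\em(b)} it can be chosen to commute with Frobenius.
\end{lem}

\begin{proof}
The !-fibers of $\CM$ and $\CB_X$ vanish outside $X'$. So $\CB_X=\mathbf j_*\mathbf j^*\CB_X$, and it suffices to construct a suitable map $M\to\CB_X|_{X'}$.

Sending a bundle to its group-scheme of automorphisms gives a map $BG|_{X'}\to B\!\on{Aut}(G_0)$, which lies over $X'\to B\Theta$. On fibers it is the map $BG_0\to BG_0^{\rm ad}$, which is an isomorphism on cohomology with coefficients in $\Lambda$. Hence $\tB_X|_{X'}$ is the twist of $\omega_{X'}\otimes\Ch^*(BG_0^{\rm ad})$ by our $\Theta$-torsor.

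By Maschke's theorem, the complex $\Ch^*(BG_0^{\rm ad})$ is $\Theta$-equivariantly isomorphic to its cohomology. For the same reason, the projection $\Hh^{>0}(BG_0)\to M_0$ has a $\Theta$-equivariant section. Twisting this section gives the required map.

In case (b), the ring $\Lambda[\Theta][\Frob^{\pm1}]$ has global dimension $1$, so the complex is isomorphic to its cohomology over this ring too. Frobenius acts on $\Hh^{2e}(BG_0)$ by the scalar $q^e$, so the section commutes with it.
\end{proof}

\sssec{}
Compose the map of the lemma with \eqref{e:ev}. By adjunction we get a map $V\to\Ch^*(\Bun_G)$, and hence a map of commutative algebras
$$\theta:\Sym(V)\to\Ch^*(\Bun_G).$$
In case (b) it commutes with Frobenius. It remains to show that $\theta$ is an isomorphism.

\ssec{Proof of Theorem \ref{t:AB}}

\sssec{}
Let $p:S\to X$ and $q:S\to W$ be the projections, and put $\CN=q_!p^!\CM$. Over $S$, the graph of $p$ is contained in the pullback of the divisor $S$. This gives a map $p^!\tB_X\to q^!\tB_S$, and hence a map $\CN\to\tB_S$. We also have the trace map $\CN\to\omega_W\otimes V$.

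Form symmetric algebras for the !-tensor product. By the definition of $\theta$, the square
$$
\CD
\Sym(\CN) @>>> \tB_S \\
@VVV @VVV \\
\omega_W\otimes\Sym(V) @>{\theta}>> \omega_W\otimes\Ch^*(\Bun_G)
\endCD
$$
commutes on $\CN$, and therefore commutes. On !-fibers at $w\in W(k)$, the top arrow is
$$\Sym\Bigl(\bigoplus_{x\in|S_w|}\CM_x\Bigr)\to\bigotimes_{x\in|S_w|}\Ch^*(BG_x),$$
which is an isomorphism by Lemma \ref{l:split}. Both sheaves are bounded below and have constructible cohomology. So the top arrow is an isomorphism.

\sssec{}
Apply $\Ch^*_c(W,-)$ to the square. By Corollary \ref{c:main}, the right arrow becomes an isomorphism in degrees $<r$. We claim that the left arrow does too. Since $r$ is arbitrarily large, this will prove the theorem.

Let $\Gamma\subset X^n\times W$ be the $n$-fold fiber power of $S$ over $W$, with its projection $p_n$ to $X^n$. The $n$-th summand of the left arrow is obtained by taking coinvariants of the symmetric group in the trace map
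$$\Ch^*_c(\Gamma,p_n^!\CM^{\boxtimes n})\to\Ch^*(X^n,\CM^{\boxtimes n})=V^{\otimes n}.$$

For $n\leq r$ this is an isomorphism, by Lemma \ref{l:incidence}.

Let $n>r$. The sheaf $\BD\CM=\mathbf j_!\BD M$ lives in degrees $\leq-4$, and $\Gamma$ is affine of dimension $2r$. By Sect.~\ref{sss:Artin} and duality, the source lives in degrees $\geq4n-2r>r$, and the target lives in degrees $\geq2n>r$. This proves the claim. \qed

\section{The numerical product formula}\label{s:num}

For completeness we deduce the identity that enters the computation of Tamagawa numbers. The trace formula for $\Bun_G$, which is the other ingredient of that computation, is not treated here or in \cite{Ga2}.

\ssec{The statement}

Let $k=\overline\BF_q$ and $\Lambda=\BQ_\ell$. Suppose that $X$ and $G$ are defined over $\BF_q$, and fix an embedding $\overline\BQ_\ell\hookrightarrow\mathbb C$. In this section $x$ runs over the closed points of the curve over $\BF_q$, and $k_x$ is the residue field at $x$.

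Consider a graded vector space $E$, finite-dimensional in each degree, with an invertible action of the geometric Frobenius. Call $E$ \emph{summable} if the sum of the absolute values of all eigenvalues of $\Frob^{-1}$ is finite. In that case put $\on{tr}(E)=\sum_i(-1)^i\on{Tr}(\Frob^{-1},E^i)$.

The following gives \cite[Theorem 20.1.3]{Ga2}.

\begin{thm}\label{t:num}
The space $\Hh^*(\Bun_G)$ is summable, and
$$\on{tr}(\Hh^*(\Bun_G))=\prod_x\frac{|k_x|^{\dim G_x}}{|G(k_x)|},$$
where the product converges absolutely.
\end{thm}

\ssec{Proof of Theorem \ref{t:num}}

\sssec{}\label{sss:BH}
For a connected linear algebraic group $H$ over $\BF_q$, the space $\Hh^*(BH)$ is summable, and its trace is $q^{\dim H}/|H(\BF_q)|$. This is the trace formula for $BH$; see \cite{Be}.

\sssec{}
Suppose first that $G$ is semi-simple over $X'$ and unipotent elsewhere. The complex $\BD M$ is a sum of terms $\mathcal L_e(e)[2e]$, where $e\geq2$ and $\mathcal L_e$ is a local system with finite monodromy. By \cite{De}, the eigenvalues of $\Frob$ on $V^\vee=\Ch^*_c(X',\BD M)$ have absolute value $\leq q^{-1}$. So, by Theorem \ref{t:AB}, the space $\Hh^*(\Bun_G)$ is summable, and its trace is
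$$\prod_i\det\bigl(1-\Frob,\Hh^i_c(X',\BD M)\bigr)^{(-1)^{i+1}}.$$
By Grothendieck's formula for the L-function of $\BD M$, this equals
$$\prod_{x\in X'}\det(1-\Frob_x^{-1},M_x)^{-1}.$$
The Euler product converges absolutely, since the eigenvalues at $x$ have absolute value $\leq|k_x|^{-2}$. Its factor at $x$ is the trace on $\Sym(M_x)=\Hh^*(BG_x)$, which is $|k_x|^{\dim G_x}/|G(k_x)|$ by Sect.~\ref{sss:BH}. For $x\notin X'$ this ratio is $1$.

\sssec{}
In general, let $N$ be the reduced divisor over which $G$ fails to be semi-simple, and let $G'$ be the dilatation of $G$ in the unit section along $N$. By \cite{MRR}, the group-scheme $G'$ is smooth, its fibers over $N$ are vector groups, and $\Bun_{G'}$ classifies $G$-bundles trivialized on $N$. So the previous case applies to $G'$.

Since $G_N$ is connected, the map $\Bun_G\to BG_N$ gives a Frobenius-equivariant spectral sequence
$$\Hh^*(BG_N)\otimes\Hh^*(\Bun_{G'})\Rightarrow\Hh^*(\Bun_G).$$
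Its initial term is summable. Hence so is its abutment, and the two traces agree. By Sect.~\ref{sss:BH}, the trace on $\Hh^*(BG_N)$ is the product of the required factors over $x\in N$. \qed

\end{document}
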